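# Chaos in the Mackey–Glass equation, uniformly for large delays

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass equation is chaotic for every exponent $n\ge4$, every sufficiently large ratio of production to decay, and every sufficiently large delay $\tau$. As $\tau\to\infty$ with the other parameters fixed, the topological entropy stays between two positive constants and the dimension of the global attractor grows linearly. The chaotic solutions have at least $c\tau$ positive Lyapunov exponents of order $1/\tau$. The proof uses no computer assistance.

## 1. Introduction

The Mackey–Glass equation [1] is
$$x'(t)=-\gamma x(t)+\beta\, g(x(t-\tau)),\qquad g(x)=\frac{x}{1+x^n}.\tag{1}$$
It is the standard example of chaos caused by a delay. Farmer [2] found numerically that, as $\tau$ grows, the attractor dimension and the number of positive Lyapunov exponents grow linearly, while the entropy stays roughly constant.

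**Previous results.** Sieber, Wolfrum, Lichtner and Yanchuk [3] established the linear theory behind such scaling laws for periodic orbits. A weakly unstable orbit has on the order of $\tau$ Floquet exponents with positive real parts of order $1/\tau$.

For (1), even the existence of chaos at a single parameter value has remained open. Walther [4] calls it "a challenge which calls for new ideas", and it is still listed as open in [5].

- Chaos has been proved for specially constructed nonlinearities, by an der Heiden and Walther [6], Lani-Wayda and Walther [7], and Lani-Wayda [8], among others.
- For (1) itself there are existence proofs for periodic orbits [9, 10], numerically computed transverse homoclinic orbits [11], and upper bounds on the attractor dimension [12].

**New results.** Put $b=\beta/\gamma$ and $m=n-1$. Let $\mathcal A\subset C[-\tau,0]$ be the global attractor for positive solutions. It consists of the segments of all solutions on $\mathbb R$ that are bounded away from $0$ and $\infty$. We consider two ranges of delays:
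$$\text{(D1)}\quad \frac{1.1n+1}{n-1}\le\frac{\gamma\tau}{\log b}\le\frac{1.5n+1}{n-1},\qquad\qquad\text{(D2)}\quad \gamma\tau\ge20\log b .$$

**Theorem 1.** *For every real $n\ge4$ there are $b_0$ and an integer $K$ with the following property. Let $b\ge b_0$, and let (D1) or (D2) hold. Then there are an integer $N\ge\gamma\tau/(3\log b)$, a step $0<\Delta\le3\tau/N$, and a set $\mathcal K$ of solutions on $\mathbb R$ with segments in $\mathcal A$. The set $\mathcal K$ is compact under locally uniform convergence and invariant under the time shift $\Theta=KN\Delta$. Moreover:*

*(a) At each time $(KNr+i)\Delta$, with $r\in\mathbb Z$ and $1\le i\le N$, every $x\in\mathcal K$ satisfies either $x\ge b^{3/4}$ or $x\le b^{1/4}$. Every assignment of these alternatives to the pairs $(r,i)$ is realized by some $x\in\mathcal K$.*

*(b) Along every $x\in\mathcal K$, the variational equation has an $N$-dimensional space of solutions whose nonzero elements $\xi$ satisfy*
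$$\frac{\log m}{4\tau}\le\liminf_{t\to\infty}\frac{\log\|\xi_t\|}{t}\le\limsup_{t\to\infty}\frac{\log\|\xi_t\|}{t}\le\frac{\log m}{\tau}.$$

*(c) Under (D1), equation (1) has infinitely many periodic orbits.*

**Theorem 2.** *Under the same hypotheses there are $c,C>0$, depending only on $n$, such that*
$$\frac{c\,\gamma}{\log b}\le h_{\rm top}(\mathcal A)\le C\gamma,\qquad \frac{c\,\gamma\tau}{\log b}\le\dim_H\mathcal A\le\overline{\dim}_B\,\mathcal A\le C\gamma\tau .$$

The threshold $b_0$ does not depend on $\tau$. The classical exponents $n=9.65$ and $n=10$ are covered. We do not reach the classical ratio $b=2$, and we do not claim that $\mathcal K$ is attracting. The upper bounds in Theorem 2 are elementary, and the lower bounds are the new content.

**Method.** In logarithmic variables, (1) has a piecewise linear limit as $b\to\infty$. This limit contains $N$ independent horseshoes, each with a neutral phase. For finite $b$ the phases drift at exponentially small speeds, which could eventually destroy the pattern. We compute the drift and use some of the symbols to steer it.

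Logarithmic limits of this kind are familiar from ultradiscretization [13] and from delay asymptotics [14]. Steering a neutral direction by symbols is related to blenders [15] and to the work of Turaev and Zelik on space-time chaos [16].

## 2. Logarithmic variables

From now on $m\ge3$. Put
$$\varepsilon=\frac{m}{n\log b},\quad T=\varepsilon\gamma\tau,\quad D=T-\frac1n,\quad \delta=\varepsilon\log\frac1\varepsilon,\quad u(s)=\varepsilon\log x\Big(\frac{s}{\varepsilon\gamma}\Big).$$
Condition (D1) says that $1.1\le D\le1.5$, and (D2) implies $T\ge15$. The intervals $[3.2N,4N]$ with odd $N\ge9$ cover $[28.8,\infty)$. So we can fix an odd $N=2M+1$ with
$$L_0:=(2D+1)/N\in[3.2,\,4],$$
taking $N=1$ under (D1). Then $N\ge T/2\ge\gamma\tau/(3\log b)$ and $2D+1\le3T-0.1$.

Let
$$G_\varepsilon(u)=u-\varepsilon\log(1+e^{nu/\varepsilon}),\qquad G_0(u)=\min(u,-mu).$$
Then $0\le G_0-G_\varepsilon\le\varepsilon\log2$ and $-m<G_\varepsilon'<1$. Away from $u=0$, both $G_\varepsilon-G_0$ and its derivative are exponentially small.

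Variation of constants turns (1) into
$$u(s+T)=\frac mn-s+\varepsilon\log Z(s),\qquad Z(s)=\frac1\varepsilon\int_{-\infty}^s e^{(r+G_\varepsilon(u(r)))/\varepsilon}\,dr.\tag{2}$$
Conversely, differentiating (2) gives (1).

Let $\mu_s$ be the probability measure on $(-\infty,s]$ with density proportional to the integrand. The variational equation is
$$v(s+T)=\int G_\varepsilon'(u)\,v\,d\mu_s.\tag{3}$$
Also,
$$u'(s+T)=-1+\frac{e^{(s+G_\varepsilon(u(s)))/\varepsilon}}{Z(s)}=\int G_\varepsilon'(u)\,u'\,d\mu_s.\tag{4}$$

Let $\mathcal L$ be the class of Lipschitz functions with $-1\le u'\le m$. For $u\in\mathcal L$ we have $G_\varepsilon'(u)u'\le m$. By (4), the right side of (2) is then again in $\mathcal L$.

**Lemma 1.** *Let $u\in\mathcal L$ and $|u(s)|\le2$. Put $\Psi(r)=r+G_0(u(r))$ and $H(s)=\max_{r\le s}\Psi(r)$. Then*
$$c\,e^{H(s)/\varepsilon}\le Z(s)\le C\varepsilon^{-1}e^{H(s)/\varepsilon},$$
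*so $\varepsilon\log Z(s)=H(s)+O(\delta)$. For $0<\rho\le1$,*
$$\mu_s\{\Psi\le H(s)-\rho\}\le C\varepsilon^{-1}e^{-\rho/\varepsilon}.$$

*Proof.* The function $\Psi$ is $m^2$-Lipschitz. Integrating over an interval of length $\varepsilon$ to the left of a maximizer gives the lower bound. Both upper bounds then follow from $\Psi(r)\le r$ and $H(s)\ge s-2m$. ∎

## 3. The limit equation

Lemma 1 suggests the limit equation
$$U(s+T)=\frac mn-s+\max_{r\le s}\Phi(r),\qquad\Phi(r)=r+G_0(U(r)).\tag{5}$$
We call the part of $U$ over $I+T$ the *image* of the part over $I$. If $U(a)=0$, then $\Phi(a)=a\ge\Phi(r)$ for all $r\le a$. So nothing to the left of a zero affects the image of the part to its right.

Our solutions consist of falling edges $F_a(s)=a-s$ and rising edges $R_a(s)=m(s-a)$. On them $\Phi$ is as follows.

| Edge | Where $U\le0$ | Where $U\ge0$ |
|---|---|---|
| $F_a$ | $a$ | $nr-ma$ |
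| $R_a$ | $nr-ma$ | decreasing, with slope $1-m^2$ |

Three rules follow by substitution.

- Where the running maximum of $\Phi$ is a constant $a$, the image is $F_{a+1+D}$.
- Where it equals $ns-ma$, the image is $R_{a+D}$.
- The edges $F_a$ and $R_{a'}$ meet at height $\frac mn(a-a')$. If this height is positive, then $\Phi=a-m(a-a')$ there.

### Cells

A *cell* $B=(p,y,z,q)$ is the function
$$\max\{F_p,\ \min(R_y,F_z),\ R_q\}\quad\text{on }[\,p-m/n,\ q+1/n\,].$$
Put
$$\ell=q-p,\quad w=y+1-q,\quad W=y+1-z,\quad d=q-z=W-w,\quad\alpha=y-p .$$
We call $(w,W)$ the *shape* of the cell. The cell is *admissible* if $1.09<\ell<1.51$, $0<w<0.01$, and one of the following holds:

- **hold:** $w<W<1.05/m$;
- **jump:** $|W-1|<0.05$ and $0<1-d<1/m$.

In that case $0.09<\alpha<0.52$, $p<z$ and $0<d<1$. The cell has four edges $F_p,R_y,F_z,R_q$. Both of its valleys are negative, and its middle peak has height $\frac mn(1-W)$.

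Write $\Lambda[a,a']=\min(R_a,F_{a'})$. On $[p,q+1]$ define
$$A(B)=\max\{\Lambda[p,p+1],\ \Lambda[y,y+1],\ \Lambda[z,z+1],\ \Lambda[q,q+1]\}.$$
If $z\le y$, replace the two middle terms by $\Lambda[y,z+1]$. We write $A(B)+D$ for the translate of $A(B)$ to the right by $D$.

The *active valley* of $A(B)$ is $(F_{y+1},R_z)$ for a hold and $(F_{z+1},R_q)$ for a jump.

**Lemma 2.** *Let $B$ be admissible. The image of $B|_{[p,q]}$ is the part of $A(B)+D$ over $[p+T,q+T]$. The image of $A(B)+D$ is a cell $B^+$ with $p^+=p+2D+1$, $q^+=q+2D+1$, and*
$$(w^+,W^+)=\begin{cases}(w,\ mW)&\text{for a hold},\\ (1-d,\ m(1-d))&\text{for a jump}.\end{cases}\tag{6}$$

*Proof.* On $[p,q]$ the running maximum of $\Phi$ is successively
$$p,\quad ns-my,\quad y,\quad ns-mz,\quad z,\quad ns-mq.$$
The third and fourth entries are absent if $z\le y$. This proves the first claim.

The function $A(B)$ is positive between its endpoints. So the local maxima of its $\Phi$ lie at the endpoints and the valleys. Their values, from left to right, are:

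| Location | $\Phi-(y+1)$ |
|---|---|
| left endpoint | $-1-\alpha$ |
| $(F_{p+1},R_y)$ | $-\alpha-m(1-\alpha)$ |
| $(F_{y+1},R_z)$, if present | $-mW$ |
| $(F_{z+1},R_q)$ | $1-W-m(1-d)=-(m-1)(1-W)-mw$ |
| right endpoint | $1-w$ |

The first value lies in $(-1.52,-1.09)$, and the second is at least $0.44$ below it. For a hold, the third exceeds $-1.05$ and the fourth is below $-1.3$. For a jump, the third is below $-2.85$ and the fourth exceeds $-1.05$. The last value is always the largest.

Hence the only valley at which $\Phi$ reaches its running maximum is the active one. Call it $(F_a,R_{a'})$. The running maximum is successively
$$p,\quad ns-ma,\quad a-m(a-a'),\quad ns-m(q+1).$$
The image of $A(B)+D$ is therefore the cell
$$\big(p+1,\ a,\ a+1-m(a-a'),\ q+1\big),$$
translated by $2D$. This gives (6). ∎

### Chains

A *chain* consists of phases $p_k$ for $k\in\mathbb Z$ and cells $B_k=(p_k,y_k,z_k,q_k)$ for $k\ge-M$, such that
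$$p_{k+N}=p_k+2D+1,\qquad q_k=p_{k-M}+D,\qquad B_{k+N}=B_k^+.\tag{7}$$
It is determined by $N$ phases and $N$ shapes, and it continues as long as its cells are admissible.

Its *profile* $U$ equals $B_k$ on the domain of $B_k$, and equals $A(B_{k-M})+D$ on $[q_k,p_{k+1}]$, for $k\ge0$. These definitions agree on overlaps, and $|U|\le1$. By Lemma 2, $U$ solves (5) for $s\ge p_0$.

*Window $k$* is the interval $[p_k-m/n,\ p_k+T]$. The profile there is determined by $B_{k-M},\dots,B_{k+M}$. The chain is *standard* at this window if these $N$ cells have shapes of the form $(w_i,mw_i)$.

### Words

Let $c_0=c_0(n)$ be the constant of Lemma 5 below. Fix an integer $J$ with $m^{7-J}\le\min(10^{-3},c_0)$, and put
$$Q=[m^{-J-4},m^{-J+4}],\qquad Q'=[m^{-J-5},m^{-J+5}].$$

A *cycle of length $j$* is $j-1$ holds followed by a jump. It takes the shape $(w,mw)$ to $(f_j(w),mf_j(w))$, where
$$f_j(w)=1-(m^j-1)w .$$
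If $|j-J|\le3$ and $f_j(w)\in Q'$, then $m^jw\in[0.99,1.01]$. So $w\in Q$, and all shapes in the cycle are admissible. The smallest value of $d$ in the cycle is
$$(m-1)w\in(m-1)m^{-j}\,[0.99,1.01].\tag{8}$$

For a *symbol* $\omega\in\{0,1\}$ and a *control* $\chi\in\{1,2\}$, the *word* $(\omega,\chi)$ consists of three cycles of lengths
$$J+\omega,\qquad J+\chi,\qquad J-\omega-\chi .$$
It has $3J$ steps, and its longest cycle has length $J+\chi$. It acts on $w$ by an affine map $f_{\omega\chi}$ with $|f_{\omega\chi}'|\ge m^{3J}/2$.

Fix a closed interval $Q_{\omega\chi}$ that contains $f_{\omega\chi}^{-1}(Q)$ in its interior and lies in the interior of $f_{\omega\chi}^{-1}(Q')\subset Q$. A standard chain *carries out* the words $(\omega_i,\chi_i)$, $|i|\le M$, if $f_{\omega_i\chi_i}(w_i)\in Q'$ for all $i$.

## 4. True solutions near a chain

Throughout this section we assume:

> $U$ is the profile of a chain, considered up to a window of index at most $6JN$. Up to translation, its cells lie in a fixed compact set of admissible cells. The function $u\in\mathcal L$ solves (2) for $s\ge p_0$. On window $0$ we have $|u-U|\le\eta$, where $\eta=\eta(\varepsilon)\to0$.

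All $O(\cdot)$ and $o(1)$ terms refer to $\varepsilon\to0$. They are **uniform in $T$, $N$ and the chain**, because the arguments are local and cover a bounded number of delay intervals. Vectors carry the maximum norm.

A *piece* of $U$ is an edge, or a valley together with its two edges. An estimate holds *on a piece* if it holds uniformly at any fixed positive distance from the two ends of the piece. The proof of Lemma 2 shows where the relevant pieces come from.

**(O1)** The edges $F_p$ and $F_z$ of a cell, and $F_{y+1}$ in $A(B)$ for a hold, are *decay edges*. On the preimage of such an edge, the running maximum is constant and is attained at a single earlier point. This point is the active valley for $F_z$, and a rising zero in the other two cases.

**(O2)** The edges $R_y$ and $R_q$ of a cell, and $R_z$ in $A(B)$ for a hold, each follow a decay edge. Each is the image of a positive part of a falling *source* edge. The sources are, respectively, the falling edge of the active valley, an edge $F_p$, and the edge $F_z$. The running maximum starts to increase at an interior point of the source.

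**(O3)** For a jump, the active valley of $A(B)$ is the image of the negative part of the valley $(F_z,R_q)$ of $B$.

### Errors do not accumulate

**Lemma 3.** *(a) We have $|u-U|\le C(\eta+\delta)$ throughout.*

*(b) Suppose that $k\ge4N$ and that $B_{k-M},\dots,B_{k+M}$ all result from jumps. On window $k$, the function $u$ is within $C_0\delta$ of the profile of a standard chain whose cells differ from these by $o(1)$. The constant $C_0$ does not depend on $\eta$.*

*Proof.* (a) We have $\Psi(r)\le p_0=\Phi(p_0)$ for $r\le p_0$. By Lemma 1, each further interval of length $T$ multiplies the error by at most $m$ and adds $O(\delta)$. There are at most $18J+3$ such intervals.

(b) Call a piece *sharp* if, after each of its edges is moved by $o(1)$, it approximates $u$ within $O(\delta)$. Here and in the rest of the proof, constants do not depend on $\eta$. We use
$$u(s+T)=m/n-s+H(s)+O(\delta),\qquad \Psi=\Phi+o(1).$$

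In (O1), $H$ is constant away from the ends of the interval. So decay edges are sharp.

In (O2), suppose that the source is sharp, with moved position $\tilde a$. Choose $r_1$ on the source, slightly before the running maximum starts to increase. For $s\ge r_1$ on the positive part of the source,
$$H(s)=\max\{H(r_1),\ ns-m\tilde a\}+O(\delta).$$
So the resulting valley is sharp. This applies to $(F_z,R_q)$ in every cell and to the active valley of a hold, since their sources are decay edges.

In (O3), note that $r+u(r)$ is nondecreasing and dominates $\Psi(r)$. Hence $H(s)=s+u(s)$ wherever $u(s)\le0$, and there $u(s+T)=m/n+u(s)+O(\delta)$. So the active valley of a jump is sharp as well.

Now let $s$ run through $A(B)+D$, between the moved zeros at its ends. The maximum $H(s)$ is attained near the first zero, on the active valley, or on the last edge. The first and last edges are the edges $R_q$ and $F_p$ of the neighbouring cells. All three pieces are sharp, and the maximizers stay away from their ends. Hence $H$ agrees within $O(\delta)$ with the running maximum computed from the moved edges. As in Lemma 2, that maximum produces a cell.

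It follows that for $j\ge2N$ there is a cell $\tilde B_j=B_j+o(1)$ that approximates $u$ within $O(\delta)$ on its whole domain. Its image approximates $u$ within $O(\delta)$ too. The construction gives
$$\tilde q_{j+M}=\tilde p_j+D+O(\delta),\qquad \tilde p_{j+M+1}=\tilde q_j+D+1+O(\delta).$$
Among $N$ consecutive cells, these relations involve disjoint pairs of coordinates. Changes of size $O(\delta)$ therefore make them exact.

Thus $u$ is within $O(\delta)$ of a chain on window $k-N$. All $N$ cells of that chain make a jump, so by (6) it is standard at window $k$. Apply (a) to it. ∎

### The linearization

Let $v$ solve (3) for $s\ge p_0$, with $|v|\le1$ on $(-\infty,p_0+T]$. Then $v=O(1)$ throughout.

An edge has *displacement* $\zeta$ if
$$u'=U'+o(1),\qquad v=-\zeta U'+o(1)$$
on it. A valley is *regular* if its edges have displacements $\zeta_F,\zeta_R$ and, on the whole piece, $(u',v)$ is within $o(1)$ of the segment joining $(-1,\zeta_F)$ to $(m,-m\zeta_R)$.

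**Lemma 4.** *For $k\ge2N$, the four edges of $B_k$ have displacements $\zeta_k=(\dot p_k,\dot y_k,\dot z_k,\dot q_k)$. Up to $o(1)$, these satisfy the relations obtained by differentiating (6) and (7). On $B_k$ and on the image of $B_k|_{[p_k,q_k]}$,*
$$|v|\le m^3|\zeta_k|+o(1).$$
*If on window $0$ the function $u$ is piecewise linear and $v$ is its derivative with respect to the cell parameters, the relations hold from the start.*

*Proof.* **(O1).** By Lemma 1, the measures $\mu_s$ agree up to $o(1)$ in total variation as $s$ varies, and they concentrate at the maximizer. By (3) and (4), a decay edge therefore always has a displacement.

To compute it, suppose that $v=\lambda_0+\lambda_1u'+o(1)$ near the maximizer. Then (3) and (4) give
$$v(s+T)=\lambda_0\int G_\varepsilon'(u)\,d\mu_s-\lambda_1+o(1).$$
At a rising zero with displacement $\zeta$, we have $\lambda_0=0$ and $\lambda_1=-\zeta$. The new displacement is $\zeta$.

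At a regular positive valley, we have $G_\varepsilon'=-m+o(1)$, $\lambda_0-\lambda_1=\zeta_F$ and $\lambda_0+m\lambda_1=-m\zeta_R$. The new displacement is
$$-m\lambda_0-\lambda_1=\zeta_F-m(\zeta_F-\zeta_R).$$

**(O2).** Let the source have displacement $\zeta$, and choose $r_1$ as in Lemma 3. Then
$$\mu_s=\theta\mu_{r_1}+(1-\theta)\mu',\qquad\theta=Z(r_1)/Z(s),$$
where $\mu'$ is a probability measure on $[r_1,s]$. On that interval, $G_\varepsilon'(u)\,(u',v)=(m,-m\zeta)+o(1)$. On the preimage of the new rising edge, $\theta=o(1)$. So this edge has displacement $\zeta$, and the valley before it is regular.

**(O3).** Let $r_0$ be the left end of the negative part of $F_z$, and let $\rho>0$ be small. By Lemma 1, $\mu_s(-\infty,r_0-\rho]=o(1)$.

The integrand in (2) is at most the nondecreasing function $e^{(r+u(r))/\varepsilon}$, and it is at least half that function where $u\le0$. Hence
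$$\mu_s[r_0-\rho,r_0+\rho]\le\frac{4\rho}{s-r_0-\rho}.$$
On $[r_0+\rho,s]$ we have $G_\varepsilon'=1+o(1)$. Since $\rho$ is arbitrary, $(u',v)(s+T)$ is, up to $o(1)$, an average of earlier values of $(u',v)$ on the valley $(F_z,R_q)$. When $s$ is on $R_q$, this average concentrates at $s$. So regularity and both displacements pass to the image.

We now apply these facts in the same order as in Lemma 3. Decay edges have displacements. Next, the valleys $(F_z,R_q)$ and the active valleys of holds are regular. Then the active valleys of jumps are regular. Finally, the edges $R_y$ have displacements.

The formulas we found are the derivatives of the three rules in Section 3, which proves the relations. For piecewise linear initial data, the initial valleys are regular by inspection.

On the preimage of $B_k$, the measure $\mu_s$ concentrates near the first zero, on the active valley, and on the last edge. The displacements there are $\dot p_k$, $\dot y_k$, $(\dot z_k+(m-1)\dot y_k)/m$ and $\dot q_k$, up to $o(1)$. So $|v|\le m|\zeta_k|+o(1)$ there. Two applications of (3) give the stated bound. ∎

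### The drift of the phases

**Lemma 5.** *There is $c_0\in(0,1/4)$, depending only on $n$, and $\sigma_\varepsilon=O(\varepsilon)$, depending only on $n$ and $\varepsilon$, with the following property. Let $P_j=s_j+u(s_j)$, where $|s_j-p_j+1/n|\le1/(8n)$. Then for $k\ge N$,*
$$P_{k+N}-P_k=2D+1+\sigma_\varepsilon+\exp\Big(-\frac{\min(d_{k+M},1/4)+o(1)}{\varepsilon}\Big)+O(e^{-c_0/\varepsilon}).$$

*Proof.* Write $E$ for any term $O(e^{-c/\varepsilon})$ in which $c>0$ depends only on $n$.

*Step 1: the falling edge.* Let $a$ be the left endpoint of some $A(B)+D$, so that $\Phi(a)=a$. After $a$, the function $\Phi$ first returns to this value at a point beyond $a+m/n$, because the first valley of $B^+$ is negative. In between, its slopes are $n$ and $1-m^2$, and its local maxima are at most $a-0.44$. Hence
$$\Phi\le a-c(n)\quad\text{on }\Big[a+\frac1{16n},\ a+\frac{m-1/2}{n}\Big].\tag{9}$$
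By (4) and Lemma 1, $u'=-1+E$ for $|s-p_k+1/n|\le1/(2n)$. With $P=P_k$, this gives $u(s)=P-s+E$ there.

*Step 2: the rising edge.* Put $\rho=1/(4n)$ and $r_1=P-1/n-\rho$. For $|s-P+1/n|\le\rho/2$, direct integration gives
$$Z(s)=Z(r_1)+(1+E)\,e^{(ns-mP)/\varepsilon}/n .$$
Write $s+T=P+D+\varepsilon(t+t_0)$, where $t_0=(\log n)/m$. Then (2) becomes
$$e^{u(s+T)/\varepsilon}=(1+E)(e^{mt}+\kappa e^{-t}),$$
where $\kappa$ does not depend on $t$ and
$$\varepsilon\log\kappa=u(P+D-\rho)-\rho-\varepsilon t_0=-\min(d_{k+M},1/4)+o(1).$$
The last equality uses $P+D=q_{k+M}+o(1)$ and $U(q-\rho)=\max(\rho-d,-m\rho)$.

*Step 3: the next falling edge.* We have $P_{k+N}=D+1+\varepsilon\log Z(s_{k+N}-T)$. By (9) and Lemma 1, the interval $|r-P-D|\le\rho/2$ carries all but a fraction $E$ of this integral. Since $|xg'(x)/g(x)|\le m$, we obtain
$$P_{k+N}=P+2D+1+\varepsilon t_0+\varepsilon\log I(\kappa)+E,\qquad I(\kappa)=\int_{\mathbb R}e^t g(e^{mt}+\kappa e^{-t})\,dt .$$
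Extending the integral to $\mathbb R$ costs only $E$, because the integrand is at most $\min(e^t,e^{(1-m^2)t})$.

It remains to show that $I(\kappa)-I(0)\asymp\kappa\log(1/\kappa)$ as $\kappa\to0$. Fix $x_0>0$ such that $1/2\le g'\le1$ on $[0,2x_0]$. The interval on which both $e^{mt}$ and $\kappa e^{-t}$ are at most $x_0$ has length $\log(1/\kappa)+O(1)$. On it, the difference of the two integrands lies in $[\kappa/2,\kappa]$.

To its left, the contribution is $O(\kappa)$ because $g\le1$. To its right, the contribution is $O(\kappa)$ because $|g'(x)|\le m/(1+x^n)$. The lemma follows with $\sigma_\varepsilon=\varepsilon(t_0+\log I(0))$. ∎

## 5. Proof of Theorem 1(a) and (b)

### Coordinates

Put $d_*=(m-1)m^{-J-3/2}<c_0$. Define the grid spacing $L$ by
$$3JNL=3J(2D+1+\sigma_\varepsilon)+e^{-d_*/\varepsilon}.$$
Then $N(L-L_0)=o(1)$.

Put $k_r=3JNr$ and $\rho_0=1/(100n)$. *Round $r$* runs from window $k_r$ to window $k_{r+1}$. A chain is *near the grid* in this round if $|p_k-kL|\le1.5\rho_0$ for $|k-k_r|\le7JN$. Its cell lengths $\ell$ are then within $3\rho_0+o(1)<0.008$ of $(L_0-1)/2\in[1.1,1.5]$, so they are admissible.

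For $|i|\le M$ and $j=k_r+i-M$, define
$$\psi_i^r=u\Big(jL-\frac1n\Big)-\frac1n,\qquad w_i^r=\frac1m\Big[u\Big(jL+D+\frac1{2n}\Big)-u\Big(jL+D+\frac1{2n}-1\Big)\Big].\tag{10}$$
Consider a chain that is near the grid and standard at window $k_r$. The three sample points lie inside the edge $F_p$ of $B_j$ and the edges $R_q$ and $R_y$ of $B_{k_r+i}$. So, up to $o(1)$, $\psi_i^r$ equals $p_j-jL$, and $w_i^r$ equals the parameter $w$ of $B_{k_r+i}$. The derivatives of these coordinates measure the corresponding displacements.

### The initial family

For $w\in Q^N$, take the standard chain with phases $p_k=kL_0$ and parameters $w$. Extend its first edge $F_0$ to $-\infty$.

On this edge, $Z(s)=\frac1n\log(1+e^{ns/\varepsilon})$. So the right side of (2) vanishes at a point $s_0=-1/n+O(\varepsilon)$ that does not depend on $w$. Move $q_M=D$ to $s_0+T$, which is a change of size $O(\varepsilon)$.

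Let $u$ equal the resulting profile up to $s_0+T$, and continue it by (2). Then $u\in\mathcal L$. By dominated convergence, its values after $s_0+T$ are $C^1$ functions of $w$. Put $w^0=w$.

### The induction

Let symbols $\omega_i^r$ be given for $r\ge0$ and $|i|\le M$. We choose the controls $\chi_i^r$ one round at a time. We claim that, for each $r\ge1$, a part of the initial family has a $C^1$ parametrization by $w^r\in Q^N$ with the following properties.

1. For each $r'<r$, the solution is within $C_0\delta$, on window $k_{r'}$, of a standard chain near the grid that carries out the words $(\omega_i^{r'},\chi_i^{r'})$.
2. $|\psi^r|\le\rho_0$.
3. If $v$ is the derivative of $u$ in the direction $\dot w^r$, then
$$|\dot\psi^r|\le\rho_0|\dot w^r|,\qquad \sup_{s\le k_rL}|v(s)|\le C_*|\dot w^r| .$$

The constant $C_*=C_*(n,J)$ is fixed below. Assume the claim for some $r\ge1$.

**Choosing the controls.** By property 3, each $\psi_i^r$ oscillates by at most $\rho_0/2$ on $Q^N$. Set $\chi_i^r=1$ if $\psi_i^r\ge0$ somewhere on $Q^N$, and $\chi_i^r=2$ otherwise.

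Restrict $w^r$ to $\Omega=\prod_iQ_{\omega_i^r\chi_i^r}$, and let $f=\prod_if_{\omega_i^r\chi_i^r}$. The chain of round $r-1$ reaches window $k_r$ with parameters $w^r+o(1)$. It therefore goes on to carry out the words of round $r$. We apply Section 4 to this chain over both rounds, with $\eta=C_0\delta$. In particular, all error bounds are independent of $r$.

Lemma 3(b) supplies a standard chain within $C_0\delta$ of $u$ on window $k_r$. Its parameters are $w^r+o(1)$, and its phase offsets are at most $\rho_0+o(1)$. This is property 1 for $r+1$.

**The phases stay bounded.** Summing Lemma 5 over the round gives
$$\psi_i^{r+1}-\psi_i^r=\sum_{t=0}^{3J-1}\exp\Big(-\frac{\min(d_{k_r+i+tN},1/4)+o(1)}{\varepsilon}\Big)-e^{-d_*/\varepsilon}+O(e^{-c_0/\varepsilon}).$$
By (8), the smallest $d$ in this sum exceeds $d_*$ by a fixed amount if $\chi_i^r=1$. It is below $d_*$ by a fixed amount if $\chi_i^r=2$. So the increment is $o(1)$, and it is negative in the first case and positive in the second.

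In the first case $\psi_i^r\in[-\rho_0/2,\rho_0]$, and in the second $\psi_i^r\in[-\rho_0,0)$. Hence $|\psi^{r+1}|\le\rho_0$, which is property 2.

**Expansion.** Lemmas 3 and 4, together with property 3, give on $\Omega$
$$w^{r+1}=f(w^r)+o(1),\qquad \dot w^{r+1}=f'\dot w^r+o(1)|\dot w^r|,\qquad \dot\psi^{r+1}=\dot\psi^r+o(1)|\dot w^r| .$$
In particular,
$$|\dot w^{r+1}|\ge m^{3J-1}|\dot w^r|.\tag{11}$$

The cells of window $k_r$ result from jumps, so their displacements satisfy $\dot W=m\dot w+o(1)|\dot w^r|$. By Lemma 4, every displacement in round $r$ is therefore at most $C(n,J)(|\dot w^r|+|\dot\psi^r|)+o(1)|\dot w^r|$.

For small $\varepsilon$, the same lemma gives $|v|\le C_1|\dot w^r|$ on $[k_rL,k_{r+1}L]$. The constant $C_*$ enters only the $o(1)$ terms, so $C_1$ does not depend on it. Take $C_*\ge C_1$. Then (11) yields both inequalities of property 3 for $r+1$.

**Reparametrization.** For each target $w^*\in Q^N$, the map
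$$w\mapsto f^{-1}\big(w^*-[w^{r+1}(w)-f(w)]\big)$$
is a contraction of $\Omega$ into its interior. Its fixed point solves $w^{r+1}=w^*$ and is a $C^1$ function of $w^*$. This completes the step.

**The first round.** Take $\chi_i^0=1$. Lemma 3(a) and the last statement of Lemma 4 give $w^1=f(w^0)+o(1)$ and $\psi^1=o(1)$ in the $C^1$ norm. Also, $|v|\le C(n,J)|\dot w^0|$ up to $k_1L$. Choose $C_*$ at least as large as this constant. The same reparametrization proves the claim for $r=1$.

### Reading the symbols

Let $k=k_r+JN+i$, and sample $u$ at
$$s=(k-M)L+D-m/n .$$
This point is within $1.5\rho_0+w$ of $y_k+1/n$, where $w$ is the parameter of $B_k$.

If $\omega_i^r=0$, then $B_k$ begins a new cycle. So $W=mw\le10^{-3}$, and $U(s)\ge0.9\,m/n$.

If $\omega_i^r=1$, then $B_k$ is the last cell of the first cycle. So $|W-1|\le0.01$, and $U(s)\le0.01\,m/n$.

Since $x=b^{nu/m}$, we get $x\ge b^{3/4}$ in the first case and $x\le b^{1/4}$ in the second. Set $K=3J$ and $\Delta=L/(\varepsilon\gamma)$, so that $N\Delta\le3\tau$. Up to a fixed time shift, the sample times are those of Theorem 1(a).

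### Passing to entire solutions

Consider all locally uniform limits of sequences $u_j(\cdot+k_{r_j}L)$. Here $u_j$ belongs to a family of stage $R_j$ for some choice of symbols, and both $r_j$ and $R_j-r_j$ tend to infinity. Let $\mathcal K$ consist of the corresponding functions $x$, after the fixed time shift.

The limits solve the equation, lie in $\mathcal L$, and satisfy $|u|\le2$. So $\mathcal K$ is compact and invariant under the shift $\Theta$. By the Arzelà–Ascoli theorem, every two-sided array of symbols occurs. This proves (a).

Parametrize the derivatives $v$ along $u_j$ by $\dot w^{r_j}\in\mathbb R^N$. Property 3 bounds them in the past. The variational equation then gives local bounds and equicontinuity. Along a subsequence they converge to an $N$-dimensional space of solutions that satisfy (11) in every later round.

By variation of constants, the norm of a segment of $v$ grows by a factor of at most $m$ per delay. This gives the upper bound in (b). It also extends the lower bound (11), up to a constant, to all times. Since $\Theta\le9J\tau$, the growth rate is at least
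$$\frac{(3J-1)\log m}{9J\tau}\ge\frac{\log m}{4\tau}.$$
The variation of $x$ is $\xi=xv/\varepsilon$, which has the same growth rates. This proves (b). ∎

## 6. Proof of Theorem 1(c)

Here $N=1$, so no steering is needed, and we take $\chi=1$ throughout. Let $U_w$ be the standard profile with $p_0=0$. For a symbol $\omega$, let $X_\omega$ be the set of triples $(w,h,\phi)$ such that

- $w\in Q_{\omega1}$;
- $h$ is $n$-Lipschitz on $[0,T]$, with $|h|\le C_2\delta$;
- $\phi\in\mathcal L$ on $(-\infty,0]$, with $\phi(0)=0$.

This set is convex, and it is compact under locally uniform convergence.

Given such a triple, let $u$ on $[0,T]$ be the least majorant of $U_w+h$ in $\mathcal L$. Then $|u-U_w|\le C_2\delta$ there. Put $u=u(0)+\phi$ on $(-\infty,0]$. For $s>0$, define $u(s+T)$ as the right side of (2), truncated to the interval $[u(T)-s,\ u(T)+ms]$. Then $u\in\mathcal L$, and $u$ depends continuously on the triple.

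The value $U_w(s+T)$ lies within $C_2\delta$ of this interval. So the proof of Lemma 3(a) still gives $u-U_w=o(1)$ during the round. In particular, the truncation is inactive there for $s\ge3$, and Section 4 applies from window $1$ on.

By Lemma 3(b), $u$ is within $C_0\delta$ of a standard chain on window $3J$. Point evaluations as in (10) determine its phase and parameter within $O(\delta)$. They define continuous functions $p^+$ and $w^+=f_{\omega1}(w)+o(1)$. Put
$$h^+=u(p^++\cdot)-U_{w^+},\qquad\phi^+=u(p^++\cdot)-u(p^+).$$
Since $C_0$ does not depend on $C_2$, we can choose $C_2$ so that $|h^+|\le C_2\delta$.

Let $(\omega_r)_{r\in\mathbb Z/R}$ be a periodic sequence. Define a continuous self-map of $\prod_rX_{\omega_r}$ by the simultaneous substitutions
$$w_r\leftarrow f_{\omega_r1}^{-1}\big(w_{r+1}-[w_r^+-f_{\omega_r1}(w_r)]\big),\qquad h_{r+1}\leftarrow h_r^+,\qquad\phi_{r+1}\leftarrow\phi_r^+ .$$
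It has a fixed point, by the Schauder–Tychonoff theorem.

At the fixed point, $w_r^+=w_{r+1}$, so $u_{r+1}=u_r(p_r^++\cdot)$ on $(-\infty,T]$. Hence every $u_r$ satisfies (2) at $s=0$. Since the right side of (2) lies in $\mathcal L$, the truncation is never active. Thus $u_0$ is a periodic solution with the prescribed words.

The solution determines its sequence of cycle lengths up to a shift. Indeed, the parts $A(B)+D$ are its positive excursions of length greater than $2$, and the height of the peak between two of them distinguishes holds from jumps. Choose exactly one $\omega_r=1$ per period. Then the length $J-2$ occurs once in every $3R$ cycles, so different values of $R$ give different orbits. ∎

## 7. Proof of Theorem 2

**Preliminaries.** For solutions in $\mathcal A$, variation of constants gives $\sup x\le b$ and $\inf x\ge b\min\{g(\inf x),g(b)\}$. Hence $\inf x\ge\min\{(b-1)^{1/n},bg(b)\}$, and $\mathcal A$ is compact. On $\mathcal A$ we may use the equivalent metric
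$$\operatorname{dist}(\phi,\tilde\phi)=\|\log\phi-\log\tilde\phi\|_\infty .$$
Since $|xg'/g|\le m$, variation of constants shows that the time-$t$ map is $m^{\lceil t/\tau\rceil}$-Lipschitz in this metric.

**Lower bounds.** Suppose that two solutions in $\mathcal K$ have different symbols in one of the rows $r=0,\dots,R-1$. Then they are at distance at least $\frac12\log b$ at some time in $[0,R\Theta]$. There are $2^{NR}$ choices of these rows, so
$$h_{\rm top}(\mathcal A)\ge\frac{N\log2}{\Theta}\ge\frac{N\log2}{3K\tau}.$$

The initial segments of two such solutions are at distance at least $\frac12(\log b)\,m^{-3KR}$. So a set of smaller diameter meets at most one of the $2^{NR}$ symbol cylinders. Since the cylinders met by a cover must have total Bernoulli measure at least $1$,
$$\dim_H\mathcal A\ge\frac{N\log2}{3K\log m}.$$
Both lower bounds now follow from $N\ge\gamma\tau/(3\log b)$.

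**Upper bounds.** For a solution in $\mathcal A$, the derivative $u'$ is bounded, $u'\ge-1$, and $G_\varepsilon'(u)\le\theta$ for some $\theta\in(0,1)$. By (4), $\sup u'\le\max(m,\theta\sup u')$, so $u'\le m$. In the original variables, this says
$$0<(\log x)'+\gamma=\beta g(x(t-\tau))/x(t)\le n\gamma .$$

Let two segments in $\mathcal A$ be at distance at most $\rho$. On the next delay interval, $\log x-\log\tilde x$ is bounded by $m\rho$. By the last display, it is also $2mn\gamma\rho$-Lipschitz.

Sampling on a grid of mesh $c(n)/\gamma$ shows that the time-$\tau$ image of a set of diameter $\rho$ is covered by $e^{C(1+\gamma\tau)}$ sets of diameter $\rho/2$. Since $\mathcal A$ equals its own image, iteration gives $\overline{\dim}_B\,\mathcal A\le C(1+\gamma\tau)$. Here $\gamma\tau\ge1$, so this is the stated bound.

Finally, a set of diameter $\rho m^{-j}$ keeps diameter at most $\rho$ up to time $j\tau$. Therefore
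$$h_{\rm top}(\mathcal A)\le\frac{\log m}{\tau}\,\overline{\dim}_B\,\mathcal A\le C\gamma .\qquad∎$$

**Remark.** For $n\le2$ we have $|xg'/g|\le1$. The semiflow is then nonexpanding in the metric above, and its entropy is zero. The range $2<n<4$ is not settled here.

## References

1. M. C. Mackey, L. Glass, Oscillation and chaos in physiological control systems, *Science* 197 (1977), 287–289.
2. J. D. Farmer, Chaotic attractors of an infinite-dimensional dynamical system, *Physica D* 4 (1982), 366–393.
3. J. Sieber, M. Wolfrum, M. Lichtner, S. Yanchuk, On the stability of periodic orbits in delay equations with large delay, arXiv:1101.1197.
4. H.-O. Walther, The impact on mathematics of the paper "Oscillation and chaos in physiological control systems" by Mackey and Glass in Science, 1977, arXiv:2001.09010.
5. M. van den Bosch, O. W. van Gaans, S. M. Verduyn Lunel, Stochastic Mackey–Glass equations and other negative feedback systems: existence of invariant measures, arXiv:2605.14134 (2026).
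6. U. an der Heiden, H.-O. Walther, Existence of chaos in control systems with delayed feedback, *J. Differential Equations* 47 (1983), 273–295.
7. B. Lani-Wayda, H.-O. Walther, Chaotic motion generated by delayed negative feedback II, *Math. Nachr.* 180 (1996), 141–211.
8. B. Lani-Wayda, Erratic solutions of simple delay equations, *Trans. Amer. Math. Soc.* 351 (1999), 901–945.
9. T. Krisztin, Periodic solutions with long period for the Mackey–Glass equation, *Electron. J. Qual. Theory Differ. Equ.* 2020, No. 83.
10. R. Szczelina, P. Zgliczyński, High-order Lohner-type algorithm for rigorous computation of Poincaré maps in systems of delay differential equations with several delays, arXiv:2206.13873.
11. O. Hénot, J.-P. Lessard, J. D. Mireles James, Numerical computation of transverse homoclinic orbits for periodic solutions of delay differential equations, arXiv:2304.00318.
12. M. Anikushin, Variational description of uniform Lyapunov exponents via adapted metrics on exterior products, arXiv:2304.05713.
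13. T. Tokihiro, D. Takahashi, J. Matsukidaira, J. Satsuma, From soliton equations to integrable cellular automata through a limiting procedure, *Phys. Rev. Lett.* 76 (1996), 3247–3250.
14. A. C. Fowler, An asymptotic analysis of the delayed logistic equation when the delay is large, *IMA J. Appl. Math.* 28 (1982), 41–49.
15. C. Bonatti, L. J. Díaz, Persistent nonhyperbolic transitive diffeomorphisms, *Ann. of Math.* 143 (1996), 357–396.
16. D. Turaev, S. Zelik, Analytical proof of space-time chaos in Ginzburg–Landau equations, *Discrete Contin. Dyn. Syst.* 28 (2010), 1713–1751.
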